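# On the ground state energy of a dilute Bose gas with zero scattering length

Claude

*Autonomous unpublished manuscript*

**Abstract.** For bosons in three dimensions whose bounded, compactly supported pair potential has a positive zero-energy solution that is constant at large distances, the scattering length $a$ vanishes, and the formula $4\pi a\rho^2$ no longer gives the leading term of the ground state energy density. We prove that the leading term is $D\rho^3/6$, where $D$ is the three-body scattering hypervolume, as predicted by Tan. The only further assumption is that no number of particles can bind, with an arbitrarily small margin. We also find the equation of state when $a$ is of order $\rho$. For small negative $a$ the system is self-bound, with energy per particle asymptotic to $-24\pi^2a^2/D$. An explicit pair potential satisfying all the assumptions is constructed.

## 1. Introduction

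Let $v$ be a bounded, even, real function on $\mathbb R^3$ that vanishes outside the unit ball, and let
$$H_N(v)=-\sum_{i=1}^N\Delta_i+\sum_{i<j}v(x_i-x_j)$$
be the Hamiltonian of $N$ bosons. Take its ground state energy per unit volume in a cube with Dirichlet conditions, and let $e^+(\rho;v)$ and $e^-(\rho;v)$ be the upper and lower thermodynamic limits at density $\rho$. We study these functions as $\rho\to0$.

For radial $v\ge0$, Dyson [5] and Lieb and Yngvason [11] proved that $e^\pm\sim4\pi a\rho^2$, where $a$ is the scattering length. The next, Lee–Huang–Yang, term is also known for repulsive potentials [1, 6, 17]. Attraction makes the problem harder, since several particles may bind even when two do not [2]. Lieb and Yngvason conjectured that their formula needs only $a>0$ and the absence of many-body bound states. Lee [9] and Yin [18] proved it when the attractive part is sufficiently shallow or narrow.

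These results do not determine the leading term when attraction exactly cancels repulsion, so that $a=0$. For this case Tan [14] predicted an energy density proportional to $\rho^3$, with a coefficient determined by three-body scattering. Zwerger [19] argued that $a=0$ is the point at which a self-bound liquid unbinds continuously; see also Bulgac's dilute droplets [4] and the numerical work [12]. A law of order $\rho^3$ was proved by Nam, Ricaud and Triay [13] when the Hamiltonian contains a non-negative three-body potential, and Visconti [16] added a non-negative pair potential. Those proofs rely on positivity of the interactions. To our knowledge, neither prediction has been proved for pair forces.

Our notion of resonance follows the work of Golovaty and Hryniv [7] on the operators $-d^2/dx^2+\varepsilon^{-2}V(x/\varepsilon)$; see also Šeba [15]. They call $V$ resonant if the Neumann problem on an interval containing its support has the eigenvalue zero. A non-resonant potential becomes a Dirichlet wall as $\varepsilon\to0$. A resonant one transmits, and the limit is found by inserting the Neumann eigenfunction as a corrector. By analogy, we call $v$ *resonant* if there is a positive even function $f$ with
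$$-\Delta f+\tfrac12vf=0\ \text{ in }\mathbb R^3,\qquad f(x)=1\ \text{ for }|x|\ge1. \tag{1}$$
For radial $v$ this means precisely that two particles do not bind and that $a=0$. It should not be confused with the case $a=\infty$. The function $f$ is $C^1$, and we put $w=\nabla\log f$.

If $H_N(v)$ has negative spectrum for some $N$, then $e^+(\rho;v)\le-c\rho$ for small $\rho$. Binding must therefore be excluded, and we exclude it with a margin. Let $d_i(r)$ be the number of $j\ne i$ with $|x_j-x_i|\le r$, and set $\nu_i=d_i(4)\mathbf 1\{d_i(4)\ge2\}$. We assume that, for some $\delta>0$,
$$H_N(v)\ge\delta\sum_{i=1}^N\nu_i\quad\text{on }L^2(\mathbb R^{3N})\text{ for all }N. \tag{2}$$
Thus a weak extra attraction, acting only when at least three particles meet, creates no bound state. No smallness of $v$ is required.

To define the coefficient, let $\mathcal X=\{x_1+x_2+x_3=0\}\subset\mathbb R^9$, with the Euclidean metric and the measure $d(x_2-x_1)\,d(x_3-x_1)$. Put
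$$F=\prod_{i<j\le3}f(x_i-x_j),\qquad \mathcal V=-2\sum_{i=1}^3w(x_i-x_j)\cdot w(x_i-x_k),$$
where $j<k$ are the two labels other than $i$. Then $H_3(v)F=\mathcal VF$, and $\mathcal V$ is bounded with compact support in $\mathcal X$. Define
$$q[\phi]=\int_{\mathcal X}F^2\bigl(|\nabla\phi|^2+\mathcal V\phi^2\bigr),\qquad D=\inf\{q[\phi]:\phi-1\in C_0^\infty(\mathcal X)\}.$$
This is Tan's hypervolume with the factor $\hbar^2/m$ absorbed. We prove that (1) and (2) imply $D>0$ and
$$e^\pm(\rho;v)=\tfrac16D\rho^3\,(1+o(1)),\qquad\rho\to0.$$

Theorem 5.1 also covers the detuned potentials $v+\lambda v_1$, where $v_1$ is bounded, even, real and supported in the unit ball. Their scattering length satisfies $4\pi a=g\lambda+O(\lambda^2)$, with
$$g=\tfrac12\int v_1f^2 .$$

The proof involves a dichotomy resembling that in [7]. Pair collisions are resonant, and the corrector $f$ removes them exactly. Larger clusters are non-resonant by (2), and those with four or more particles can be enclosed in a Dirichlet wall at negligible cost. We also use the cell method of [11], Yin's separation of isolated pairs [18], geometric localization (see [10]), and the convexity argument of M. and T. Hoffmann-Ostenhof [8]. The trial state is of Jastrow type with a local cutoff on the particle number; for a related cutoff see [3].

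Sections 2, 3 and 4 deal with pairs, triples and larger clusters, respectively. The main theorem is proved in section 5. In section 6 we construct a potential satisfying (1) and (2). It is not radial: the theorem applies to radial potentials, but we have not verified (2) for any of them.

*Notation.* The bosonic ground state energy equals the energy without symmetry restrictions, so we work with arbitrary real $\Psi\in H^1(\mathbb R^{3N})$. We write $H[\Psi]$ for the form of $H_N(v)$, and $\langle A\rangle=\int A\Psi^2$. Constants $C,c>0$ depend only on $v,\delta,v_1$, unless a subscript or the text indicates otherwise. For a set $\tau$ of labels, $z_\tau$ is the centre of mass and $r_\tau^2=\sum_{i\in\tau}|x_i-z_\tau|^2$. A *grid* is a partition of $\mathbb R^3$ into equal cubes, and $n_Q$ is the number of particles in a cube $Q$.

We use two standard consequences of the Sobolev, Hardy and Poincaré inequalities:
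$$\int_{B(x,1)}h^2\le Ct^{-3}\int_{B(x,t)}h^2+C\int_{B(x,t)}|\nabla h|^2,\qquad t\ge1, \tag{3}$$
$$\int_{Q^n\cap\{|x_i-x_j|\le t\}}(\Phi-\bar\Phi)^2\le Ct^2\int_{Q^n}|\nabla\Phi|^2,\qquad t>0, \tag{4}$$
where $\bar\Phi$ is the mean of $\Phi$ over $Q^n$.

## 2. Resonant pairs

Conditions (1) and (2) are assumed through section 5. Let $\zeta(t)$ equal $0$ for $t\le2$, $t-2$ on $[2,3]$, and $1$ for $3\le t\le\infty$. Set
$$\zeta_{ij}=\zeta\Bigl(\min_{k\ne i,j}\bigl|x_k-\tfrac12(x_i+x_j)\bigr|\Bigr),\qquad Y_i=\sum_{j\ne i}\zeta_{ij}\,w(x_i-x_j),$$
$$W_i=\tfrac12\sum_{j\ne i}v(x_i-x_j)-\operatorname{div}_iY_i-|Y_i|^2 .$$
For each $i$, at most one $j$ has both $|x_i-x_j|\le1$ and $\zeta_{ij}\ne0$, so $|Y_i|\le C$. The functions $Y_i$ and $W_i$ depend only on the particles in $B(x_i,4)$. Equation (1) reads $\operatorname{div}w+|w|^2=v/2$. Hence $W_i=0$ when $\nu_i=0$, and $|W_i|\le C\nu_i$ everywhere.

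Introduce the densities
$$\xi_i[\Psi]=\nabla_i\Psi-Y_i\Psi,\qquad h_i[\Psi]=|\xi_i|^2+W_i\Psi^2,\qquad p_i[\Psi]=|\xi_i|^2+\nu_i\Psi^2 .$$
Integration by parts and (2) give
$$H[\Psi]=\sum_i\int h_i,\qquad |h_i|\le Cp_i,\qquad \mathcal E:=\sum_i\int p_i\le CH[\Psi]. \tag{5}$$

We often let a set $T$ of $n$ particles move and freeze the others. Call a frozen particle *lonely* if no other frozen particle lies within distance $2$ of it. Let $\Gamma_T$ be the product of $f(x_i-x_j)$ over the pairs in $T$ and over the pairs with $i\in T$ and $j$ lonely. For $i\in T$, the field $\nabla_i\log\Gamma_T$ is bounded by $C_n$ and equals $Y_i$ when $\nu_i=0$. Uniformly in the frozen positions, therefore,
$$C_n^{-1}\le\Gamma_T\le C_n,\qquad|\nabla_i(\Psi/\Gamma_T)|^2\le C_np_i,\quad i\in T. \tag{6}$$

**Lemma 2.1.** *Let $\kappa_\ell(n)=n\min(1,n^2\ell^{-6})\mathbf 1\{n\ge3\}$. For every grid of side $\ell\ge1$ and every $t\ge1$,*
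$$\Bigl\langle\sum_Q\kappa_\ell(n_Q)\Bigr\rangle\le C\mathcal E,\qquad\bigl\langle\#\{i:d_i(t)\ge2\}\bigr\rangle\le Ct^6\mathcal E .$$

**Proof.** Let a triple $T$ move in a cube $Q$ of side $\ell\ge1$, and put $\Phi=\Psi/\Gamma_T$. The configurations of diameter at most $1$ have measure at least $c\ell^3$, and $\nu_i\ge2$ on them. By (4) and (6),
$$\ell^3\bar\Phi^2\le C\int_{Q^3}\sum_{i\in T}p_i.$$
The Poincaré inequality then gives $\int_{Q^3}\Psi^2\le C\ell^6\int_{Q^3}\sum_{i\in T}p_i$.

Now suppose that $Q$ contains $n\ge3$ particles. Divide it into $k^3$ equal cubes, where
$$k=\max\bigl(1,\lfloor\min(\ell,(n/4)^{1/3})\rfloor\bigr).$$
Each assignment of the particles to these cubes contains at least $(n-2k^3)/3\ge n/9$ disjoint triples lying in a common small cube. Apply the preceding bound to each triple. Since $n(k/\ell)^6\ge c\kappa_\ell(n)$, summation over assignments and over $Q$ proves the first estimate.

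Every ball of radius $t$ lies in a cube of one of eight shifted grids of side $4t$. This gives the second estimate. $\square$

**Lemma 2.2.** *Let $m_{ij}\in\{0,1\}$ be measurable and independent of $x_i$, and let $N'$ count the $j$ for which some $m_{ij}=1$. Then, for $t\ge2$,*
$$\Bigl\langle\sum_{i\ne j}m_{ij}\mathbf 1\{|x_i-x_j|\le1\}\Bigr\rangle\le Ct^3\mathcal E+Ct^{-3}\langle N'\rangle .$$

**Proof.** Freeze all particles except $i$. Let $s_j$ be the smaller of $t$ and the distance from $x_j$ to the other frozen particles. The terms with $s_j<2$ add up to at most $\nu_i$. For the remaining terms, apply (3) to $\Psi/\Gamma_{\{i\}}$ on the disjoint balls $B(x_j,s_j/2)$, and sum over $i$.

The gradient terms contribute at most $C\mathcal E$ by (6). The balls with $s_j=t$ contribute at most $Ct^{-3}\langle N'\rangle$, because in a given configuration each $j$ occurs with at most one $i$. Finally, if $s_j<t$, $2^k\le s_j<2^{k+1}$ and $x_i\in B(x_j,s_j/2)$, then $d_i(2^{k+2})\ge2$. By lemma 2.1, these balls contribute at most $C\sum_{2^k\le t}2^{-3k}2^{6k}\mathcal E\le Ct^3\mathcal E$. $\square$

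The next lemma localizes the absence of bound states. Cutting the gas separates many interacting pairs, and their potential energy is much larger than $\mathcal E$. The resonance allows us to cancel their effect.

**Lemma 2.3.** *Let $\vartheta:\mathbb R^3\to[0,\pi/2]$ be Lipschitz, let $\chi=\sin\vartheta$, and let $\Sigma$ be the $5$-neighbourhood of $\{0<\chi<1\}$. Then*
$$\sum_i\int\chi(x_i)^2h_i\ge-C\sum_i\int\bigl(\mathbf 1_\Sigma(x_i)\,p_i+|\nabla\vartheta(x_i)|^2\Psi^2\bigr).$$

**Proof.** For a set $S$ of labels put
$$J_S=\prod_{i\in S}\sin\vartheta(x_i)\prod_{j\notin S}\cos\vartheta(x_j),\qquad\Psi_S=J_S\Psi,\qquad\psi_S=\Bigl(\int\Psi_S^2\,dx_{S^c}\Bigr)^{1/2}.$$
Then $\psi_S\in H^1$. Let $Y_i^S$ and $W_i^S$ be computed from the particles of $S$ alone.

Define $k_{ij}=\frac12\zeta_{ij}\bigl(1-f(x_i-x_j)^{-2}\bigr)$. By (1), this Lipschitz function vanishes for $|x_i-x_j|\ge1$, and so $\int\nabla_j(k_{ij}\Psi_S^2)\,dx_j=0$. Adding these identities for $j\notin S$, we obtain, for $i\in S$,
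$$\psi_S(\nabla_i-Y_i^S)\psi_S=\int\Psi_SA_i\,dx_{S^c},\qquad A_i=\xi_i[\Psi_S]+2\sum_{j\notin S}k_{ij}\,\xi_j[\Psi_S]+R_i\Psi_S,$$
where
$$R_i=Y_i-Y_i^S+\sum_{j\notin S}(\nabla_jk_{ij}+2k_{ij}Y_j).$$
Each sum has at most one non-zero term, so $|R_i|\le C$.

Moreover, $R_i=0$ if $\nu_i=0$. The only case to check is that of a single neighbour $j\notin S$. With $f$ and $w$ evaluated at $x_i-x_j$, we then have
$$R_i=w-f^{-2}w-(1-f^{-2})w=0.$$

By (2) and the Cauchy–Schwarz inequality,
$$0\le\sum_SH[\psi_S]\le\sum_S\sum_{i\in S}\int\bigl(|A_i|^2+W_i^S\Psi_S^2\bigr).$$
Suppose that $x_i$ is farther than $4$ from $\{0<\chi<1\}$ and $J_S\ne0$. Then every particle in $B(x_i,4)$ belongs to $S$, and the integrand equals $J_S^2h_i[\Psi]$. The remaining terms are bounded in total by $C\sum_S\sum_i\int\mathbf 1_\Sigma(x_i)p_i[\Psi_S]$. The lemma follows from $|h_i|\le Cp_i$ and the identities
$$\sum_{S\ni i}J_S^2=\chi(x_i)^2,\qquad\sum_Sp_i[\Psi_S]=p_i[\Psi]+|\nabla\vartheta(x_i)|^2\Psi^2 .\qquad\square$$

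## 3. Triple collisions

**Lemma 3.1.** *We have $0<D<\infty$, and for every $t>0$,*
$$\limsup_{\rho\to0}\frac{e^+(t\rho;v+\rho v_1)}{t\rho^3}\le gt+\tfrac16Dt^2 .$$

**Proof.** Fix $\phi$ with $\phi-1\in C_0^\infty(\mathcal X)$, and regard it as a translation invariant function of three points. In this proof constants may depend on $\phi$ and $t$. Let $\Lambda$ be a cube with $N/|\Lambda|\to t\rho$, and let $\chi(x)=\min(1,\operatorname{dist}(x,\Lambda^c))$. Define
$$\Psi_N=\prod_i\chi(x_i)\prod_{i<j}f(x_i-x_j)\prod_{i<j<k}\phi(x_i,x_j,x_k)\prod_{|\tau|=4}\zeta(\operatorname{diam}x_\tau),\qquad Z_N=\|\Psi_N\|^2.$$
Choose $R\ge4$ so that each factor involving several particles equals $1$ when their diameter is at least $R$.

Removing particle $i$ gives $\Psi_N=\Pi_i\Psi_{N-1}$, where $\Pi_i$ collects the factors containing $x_i$. On $\{\Psi_{N-1}\ne0\}$, every unit ball contains at most three of the remaining particles. There $|\Pi_i|+|\nabla_i\Pi_i|+\nu_i\le C$, and hence
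$$\Psi_N^2+|h_i[\Psi_N]|\le C\Psi_{N-1}^2 . \tag{7}$$
Also $\Pi_i=1$ if $x_i$ is farther than $R$ from the other particles and from $\Lambda^c$. Integrating over $x_i$, we get
$$Z_k=|\Lambda|Z_{k-1}\bigl(1+O(\rho)+O(|\Lambda|^{-1/3})\bigr),\qquad k\le N. \tag{8}$$

By (7) and (8), the particles within distance $2R$ of $\partial\Lambda$ contribute $o(N)Z_N$ to the energy. For any other particle $i$,
$$h_i[\Psi_N]=\sum_{\tau\ni i,\ |\tau|=3}h_i[F\phi](x_\tau)\,\Psi_{N-3}^2(x_{\tau^c})$$
unless $d_i(2R)\ge3$. In the latter case, iteration of (7) bounds the difference of the two sides by $C\sum\Psi_{N-4}^2$. Here the sum runs over the removals of $i$ together with three particles of $B(x_i,2R)$. Since $\int_{\mathcal X}\sum_ih_i[F\phi]=q[\phi]$,
$$H[\Psi_N]=\binom N3|\Lambda|\,q[\phi]Z_{N-3}+O(N^4|\Lambda|Z_{N-4})+o(N)Z_N .$$
The same argument with one particle fewer gives
$$\sum_{i<j}\int v_1(x_i-x_j)\Psi_N^2=\binom N2|\Lambda|\,2g\,Z_{N-2}+O(N^3|\Lambda|Z_{N-3})+o(N)Z_N .$$
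With (8), this proves the upper bound with $q[\phi]$ in place of $D$.

Now take $v_1=0$, $t=1$ and a grid of side $(4/\rho)^{1/3}$. At least $N/2-o(N)$ particles lie in cubes with $n_Q\ge3$. Lemma 2.1 and (5) give $e^-(\rho;v)\ge c\rho^3$, with $c$ independent of $\phi$. Thus $q[\phi]\ge6c$, and we may take the infimum over $\phi$. $\square$

Let $\mathcal B_R$ be the ball of radius $R$ in $\mathcal X$, and put $m_R=\int_{\mathcal B_R}F^2$. This quantity is of order $R^6$.

**Lemma 3.2.** *Let $0<\eta<1$ and $\mu_R=(1-\eta)D/m_R$. For all sufficiently large $R$ and all $\phi\in H^1(\mathcal B_R)$,*
$$\int_{\mathcal B_R}F^2\bigl(|\nabla\phi|^2+\mathcal V\phi^2\bigr)\ge\mu_R\int_{\mathcal B_R}F^2\phi^2 . \tag{9}$$

**Proof.** Separating the centre of mass in (2) with $N=3$ gives $q[u]\ge c\int_{\operatorname{supp}\mathcal V}u^2$ for compactly supported $u\in H^1(\mathcal X)$. For a constant $b$, expansion of the square gives
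$$q[b+u]\ge c\int_{\operatorname{supp}\mathcal V}u^2-Cb^2.$$
By definition, $q[b+u]\ge Db^2$. Since $D>0$, the two bounds imply
$$\Bigl|\int\mathcal VF^2(b+u)^2\Bigr|\le Cq[b+u]. \tag{10}$$

Write the left side of (9) as $I_1+I_2$, where $I_1$ is the gradient term. Let $\bar\phi$ be the mean of $\phi$ over $\mathcal B_R$, and let $r$ be the radius in $\mathcal X$. Put $\tilde\phi=\bar\phi+\beta(\phi-\bar\phi)$, where $\beta=1$ for $r\le6$, $\beta=\log(R/r)/\log(R/6)$ for $6\le r\le R$, and $\beta=0$ beyond.

The Hardy–Poincaré inequality $\int_{\mathcal B_R}r^{-2}(\phi-\bar\phi)^2\le CI_1$ yields
$$q[\tilde\phi]\le(1+\varepsilon)I_1+I_2,\qquad\varepsilon=C/\log R.$$
By (10), $|I_2|\le Cq[\tilde\phi]$. Consequently, for large $R$,
$$I_1+I_2\ge(1-C\varepsilon)q[\tilde\phi]\ge(1-C\varepsilon)D\bar\phi^2,\qquad I_1\le C(I_1+I_2).$$
The Poincaré inequality gives $\|F\phi\|_{L^2(\mathcal B_R)}\le m_R^{1/2}|\bar\phi|+CRI_1^{1/2}$. Since $R^2=o(m_R)$, (9) follows. $\square$

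## 4. Clusters of four or more particles

We first construct a cutoff that detects four close particles near a point $y$ and costs only a small fraction of the energy. Given a length $L$ and a family of functions $A_y$, write
$$[\![A]\!]=L^{-3}\int_{\mathbb R^3}\langle A_y\rangle\,dy.$$

**Lemma 4.1.** *For every $R\ge1$ and $\varepsilon>0$ there is $l$ such that, for all $L\ge l$ and all $N$, there exist Lipschitz functions $\theta_y:\mathbb R^{3N}\to[0,\pi/2]$ with the following properties:*

(a) *$\theta_y=\pi/2$ if some quadruple has $r_\tau\le4R$ and $z_\tau\in B(y,2L)$;*

(b) *$\theta_y=0$ if $B(y,6L)$ contains at most three particles;*

(c) *$[\![|\nabla\theta|^2]\!]\le\varepsilon\mathcal E$ and $[\![\sin^2\theta]\!]\le Cl^6\mathcal E$ for every $\Psi$.*

**Proof.** Put $\alpha=13/2$. Fix a smooth function $0\le\beta\le1$ that equals $1$ on $[0,2]$ and $0$ on $[3,\infty)$. For parameters $s\ge1$ and $0<u<1/2$, let $l=u^{-3}$ and
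$$\gamma_\tau=\beta(r_\tau/l)\,\beta(|z_\tau-y|/L),\qquad\sigma_\tau=(s^2+r_\tau^2)^{1/2},\qquad U=u+\sum_{|\tau|=4}\gamma_\tau^{\alpha+2}\sigma_\tau^{-\alpha}.$$
Let $Z=\nabla\log U$. We claim that $s$ can be fixed so that
$$[\![|Z|^2]\!]\le C\mathcal E, \tag{11}$$
with $C$ independent of $u$ and $L\ge l$.

Set $t_\tau=\gamma_\tau/\sigma_\tau$ and
$$A=U^{-1}\sum_\tau t_\tau^{\alpha+2},\qquad A_i=U^{-1}\sum_{\tau\ni i}t_\tau^{\alpha+2},\qquad B=l^{-2}U^{-1}\sum_\tau t_\tau^\alpha .$$
Then $A\le s^{-2}$ and $\sum_iA_i=4A$. Both $Z_i$ and $A_i$ vanish unless $x_i\in B(y,6L)$.

The function $r_\tau$ is the distance to a subspace of codimension $9$. Hence $\Delta\sigma_\tau^{-\alpha}\le-\alpha(7-\alpha)\sigma_\tau^{-\alpha-2}$. The derivatives of $\gamma_\tau$ of orders one and two are $O(l^{-1})$ and $O(l^{-2})$. The product rule and Young's inequality therefore give
$$\frac{\Delta U}U\le-A+CB,\qquad\frac{|\Delta_iU|}U\le CA_i+\frac C{l^2U}\sum_{\tau\ni i}t_\tau^\alpha .$$

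Let $\Phi_i=\Psi/\Gamma_{\{i\}}$. The identity $\int\operatorname{div}_i(Z_i\Phi_i^2)=0$ implies
$$\tfrac12\int|Z_i|^2\Phi_i^2\le\int\frac{\Delta_iU}U\,\Phi_i^2+2\int_{\{Z_i\ne0\}}|\nabla_i\Phi_i|^2 .$$
We have $\Phi_i=\Psi$ unless $d_i(1)\ge1$. Summing over $i$, integrating over $y$ and using (6), we find
$$[\![|Z|^2+A]\!]\le C\mathcal E+C[\![B]\!]+C\sum_i[\![A_i\mathbf 1\{d_i(1)\ge1\}]\!]. \tag{12}$$

Consider the last sum. The part where $d_i(3s)\ge2$ is at most $Cs^6\mathcal E$ by lemma 2.1. For the rest, freeze all particles except $i$. The neighbour $x_j$ then has no other frozen particle within distance $2s$, so the corresponding balls $B(x_j,s)$ are disjoint. Apply (3) to $A_i^{1/2}\Phi_i$ on these balls. Direct differentiation gives
$$\sum_i|\nabla_iA_i^{1/2}|^2\le\frac2U\sum_\tau|\nabla t_\tau^{1+\alpha/2}|^2+\frac12\sum_iA_i|Z_i|^2\le Cs^{-2}(A+|Z|^2)+CB.$$
The last sum in (12) is thus at most
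$$Cs^{-2}[\![A+|Z|^2]\!]+C[\![B]\!]+Cs^6\mathcal E.$$
Fix $s$, depending only on $v$, so large that the first term is absorbed. Then
$$[\![|Z|^2+A]\!]\le C\mathcal E+C[\![B]\!]. \tag{13}$$

To estimate $B$, let $m$ be the number of quadruples with $\gamma_\tau>0$, and put $X=u^{-1}l^{-17/2}m$. Hölder's inequality gives $B\le A^{13/17}X^{4/17}$. Use Young's inequality when $X\le1$, and $A\le1$ when $X\ge1$. For any $\varepsilon'>0$ this gives
$$B\le\varepsilon'A+C_{\varepsilon'}\min(X^{3/4},X^{1/4}).$$
Next, $m\le\sum_Qn_Q^4$, where $Q$ runs over the cubes of eight shifted grids of side $12l$ that meet $B(y,3L)$ and have $n_Q\ge4$. By subadditivity,
$$\min(X^{3/4},X^{1/4})\le u^{-1}\sum_Q\min\bigl(l^{-51/8}n_Q^3,\ l^{-17/8}n_Q\bigr)\le Cu^{-1}l^{-3/8}\sum_Q\kappa_{12l}(n_Q).$$
Since $u^{-1}l^{-3/8}\le1$, lemma 2.1 gives $[\![B]\!]\le\varepsilon'[\![A]\!]+C_{\varepsilon'}\mathcal E$. With (13), this proves (11).

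Finally, set
$$\theta_y=\frac\pi2\min\Bigl(1,\frac{2\log(U/u)}{|\log u|}\Bigr).$$
In situation (a) we have $U\ge(s^2+16R^2)^{-\alpha/2}\ge u^{1/2}$ if $u$ is small. In situation (b) we have $U=u$. By (11), $[\![|\nabla\theta|^2]\!]\le C|\log u|^{-2}\mathcal E$, which is at most $\varepsilon\mathcal E$ for small $u$. Lastly, $\theta_y>0$ forces $m\ge1$, so lemma 2.1 gives the second bound in (c). $\square$

**Lemma 4.2.** *Let $R\ge7$ be such that (9) holds, and let $\varepsilon>0$. There is $L_1$, independent of $N$ and $\Psi$, such that*
$$H[\Psi]\ge\mu_R\langle\mathcal T\rangle-C\varepsilon\mathcal E,$$
*where $\mathcal T$ counts the triples with $r_\tau<R$ that have no other particle within distance $L_1$ of $z_\tau$.*

**Proof.** We may assume $\varepsilon<1/2$. Take $l$ from lemma 4.1 and $L\ge\max(l,R\varepsilon^{-2})$. Let $\vartheta_y$ equal $\pi/2$ on $B(y,(1-\varepsilon)L)$, vanish outside $B(y,L)$, and be linear in the radius in between. Put $\chi_y=\sin\vartheta_y$ and
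$$E_y[\Psi]=\sum_i\int\chi_y(x_i)^2h_i[\Psi].$$
Then $\int E_y[\Psi]\,dy=\|\chi_0\|^2H[\Psi]$, where $\|\chi_0\|^2\ge cL^3$. Expanding the squares gives
$$E_y[\Psi]\ge E_y[\Psi\sin\theta_y]+E_y[\Psi\cos\theta_y]-\langle|\nabla\theta_y|^2\rangle, \tag{14}$$
and also $p_i[\Psi\sin\theta_y]+p_i[\Psi\cos\theta_y]=p_i[\Psi]+|\nabla_i\theta_y|^2\Psi^2$.

Apply lemma 2.3 to $\Psi\sin\theta_y$. The set $\Sigma$ has volume at most $C\varepsilon L^3$. If $n_y$ denotes the number of particles in $B(y,L)$, we obtain
$$L^{-3}\int E_y[\Psi\sin\theta_y]\,dy\ge-C\varepsilon\mathcal E-C(\varepsilon L)^{-2}[\![n\sin^2\theta]\!]. \tag{15}$$

Now let $\Psi'=\Psi\cos\theta_y$. Call a triple *active* if $r_\tau<R$ and $z_\tau\in B(y,L+R)$. Where $\Psi'\ne0$, property (a) excludes any other particle within $3R$ of the centre of an active triple. Active triples are therefore disjoint, and $Y_i$ and $W_i$ for their members are those of the three-particle system. Every other particle in $B(y,L)$ has $\nu_i=0$, so $h_i[\Psi']\ge0$ and its term may be dropped.

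For $i$ in an active triple, replace $\chi_y(x_i)^2$ by $\chi_y(z_\tau)^2$. The error is at most $CR(\varepsilon L)^{-1}p_i[\Psi']\le C\varepsilon p_i[\Psi']$. Then fix $\tau$, its centre $z_\tau$ and the other particles, and integrate over the relative coordinates in $\mathcal B_R$.

The three-particle field $Y$ satisfies $\sum_iY_i=0$. Thus the centre of mass derivative gives a separate non-negative term, which we drop. Since $Y=\nabla\log F$ for $r_\tau\ge6$, integration by parts turns the remaining integral into the left side of (9), with $\phi=\Psi'/F$ and no boundary term. Therefore
$$E_y[\Psi']\ge\mu_R\Bigl\langle\cos^2\theta_y\sum_{|\tau|=3,\ r_\tau<R}\chi_y(z_\tau)^2\Bigr\rangle-C\varepsilon\sum_i\int_{\{x_i\in B(y,2L)\}}p_i[\Psi'] .$$
If $\chi_y(z_\tau)\ne0$ and no other particle lies within $7L$ of $z_\tau$, then $\theta_y=0$ by (b). Integrate (14) over $y$ and use (15) and (c). For any $L_1\ge7L$ we get
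$$H[\Psi]\ge\mu_R\langle\mathcal T\rangle-C\varepsilon\mathcal E-C(\varepsilon L)^{-2}[\![n\sin^2\theta]\!]. \tag{16}$$

It remains to choose $L$. Let $b=\varepsilon^3l^{-6}$, and fix a grid of side $L_0\ge\max(l,R\varepsilon^{-2},3/b)$. Consider the lengths $L=2^jL_0\le L_0^2$ with $j\ge0$. Call a cube *heavy* if $n_Q>bL_0^3/L$; in particular, a heavy cube has $n_Q\ge3$. The other cubes contribute at most $64bL^2$ to $n_y$. Hence, by (c),
$$L^{-2}[\![n\sin^2\theta]\!]\le C\varepsilon^3\mathcal E+CL^{-2}\Bigl\langle\sum_{Q\text{ heavy}}n_Q\Bigr\rangle .$$
For each cube, summing a geometric series gives
$$\sum_LL^{-2}n_Q\mathbf 1\{n_Q>bL_0^3/L\}\le2b^{-2}\kappa_{L_0}(n_Q).$$
By lemma 2.1, for one of these lengths the heavy cubes contribute at most $Cb^{-2}\mathcal E/\log L_0$. Choose $L_0$ with $b^{-2}/\log L_0\le\varepsilon^3$ and put $L_1=7L_0^2$. Then (16) proves the lemma. $\square$

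## 5. What is the equation of state near zero scattering length?

**Theorem 5.1.** *Let $v$ satisfy (1) and (2). Then $D>0$ and*
$$\lim_{\rho\to0}\frac{e^\pm(\rho;v+\rho v_1)}{\rho^3}=\min_{t\ge1}\Bigl(gt+\frac{Dt^2}6\Bigr)=\begin{cases}g+D/6,&g\ge-D/3,\\[2pt]-3g^2/(2D),&g\le-D/3.\end{cases} \tag{17}$$
*In particular, $e^\pm(\rho;v)=\frac16D\rho^3(1+o(1))$. If $g<0$, the operators on the whole space satisfy*
$$\lim_{\lambda\downarrow0}\lambda^{-2}\inf_N\frac{\inf\operatorname{spec}H_N(v+\lambda v_1)}N=-\frac{3g^2}{2D}. \tag{18}$$

**Proof.** The upper bounds follow from lemma 3.1. For (17), confine the particles to a cube whose volume is smaller by a factor $t\ge1$. For (18), take $t=-3g/D$.

For the lower bounds we denote the small parameter by $\rho$ in both cases, and put $V_1=\sum_{i<j}v_1(x_i-x_j)$. It suffices to consider normalized $\Psi$ with
$$H[\Psi]+\rho\langle V_1\rangle\le(|g|+D)\rho^2N.$$
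Apply lemma 2.2 with $m_{ij}=1$ and $t^3=c/\rho$, where $c$ is small. Together with (5), this gives
$$\mathcal E\le C\rho^2N. \tag{19}$$

Fix a small $\eta>0$, and set $M=\eta^{-1}$, $K=\eta^{-2}$ and $\ell=(M/\rho)^{1/3}$. Let $R$ be large, depending on $\eta$, and take $L_1$ from lemma 4.2 with $\varepsilon=\eta$. The estimates below hold for sufficiently small $\rho$, uniformly in $N$.

By averaging over translations, choose a grid of side $\ell$ for which the expected number of particles within distance $1$ of a cube boundary is at most $CN/\ell$. Lemma 2.1 and (19) give
$$\Bigl\langle\sum_Qn_Q\mathbf 1\{n_Q\ge K\}\Bigr\rangle\le C\ell^6K^{-2}\mathcal E\le C\eta^2N. \tag{20}$$

Suppose that a cube $Q$ contains exactly the particles of a set $T$, with $n=|T|\le K$. Freeze the others and put $\Phi=\Psi/\Gamma_T$. Let $k$ be a function on $Q^n$ with $|k|\le C$, supported in $\{|x_i-x_j|\le t\}$. By (4) and (6),
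$$\Bigl|\int k\Psi^2-\bar\Phi^2\int k\Gamma_T^2\Bigr|\le\eta\bar\Phi^2\int|k|\Gamma_T^2+C_\eta t^2\int\sum_{i\in T}p_i, \tag{21}$$
where all integrals are over $Q^n$. We use three choices of $k$.

- For $k=1$, take $t=2\ell$. Then $\int k\Gamma_T^2=\ell^{3n}(1+o(1))$.
- For $k=v_1(x_i-x_j)$, take $t=1$. Then $\int k\Gamma_T^2=\ell^{3n-3}(2g+o(1))$.
- For a triple $\tau\subset T$, let $k$ be the indicator that $r_\tau<R$ and that $z_\tau$ is farther than $L_1$ from $\partial Q$ and from the other particles of $T$. Take $t=2R$. Then $\int k\Gamma_T^2=\ell^{3n-6}(m_R+o(1))$.

These asymptotics, as $\ell\to\infty$, are uniform in the frozen positions. Indeed, $\Gamma_T$ is bounded, and any further close pair, or any particle near $\partial Q$, occurs on a vanishing fraction of the region concerned.

Eliminate $\bar\Phi$ by means of the first choice. Then integrate over the frozen positions and sum over $T$ and $Q$. Writing $\sum'$ for the sum over cubes with $n_Q\le K$, we get from the third choice
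$$\mu_R\langle\mathcal T\rangle\ge(1-C\eta)D\ell^{-6}\Bigl\langle{\sum}'\binom{n_Q}3\Bigr\rangle-C_\eta(R^{-4}+\ell^{-4})\mathcal E. \tag{22}$$
We fix $R$ so large that $C_\eta R^{-4}\le\eta$.

The second choice handles the pairs lying in a common cube with $n_Q\le K$. For the other pairs use lemma 2.2 with $t^3=\eta/\rho$. Set $m_{ij}=1$ if $x_j$ is within distance $1$ of a cube boundary, or if its cube contains at least $K$ particles other than $i$. By (20) and the choice of grid, $\langle N'\rangle\le C\eta^2N$. Thus
$$\langle V_1\rangle\ge(2g-C\eta)\ell^{-3}\Bigl\langle{\sum}'\binom{n_Q}2\Bigr\rangle-C_\eta\mathcal E-C\eta\rho N. \tag{23}$$

Put $t_Q=n_Q/M$ if $n_Q\le K$, and $t_Q=0$ otherwise. By (19), (20) and lemma 2.1,
$$M\Bigl\langle\sum_Qt_Q\Bigr\rangle=N(1+O(\eta^2)),\qquad M\Bigl\langle\sum_Qt_Q^3\Bigr\rangle\le CN.$$
Combine lemma 4.2 with (22) and (23), and replace the binomial coefficients by their leading powers. This gives
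$$H[\Psi]+\rho\langle V_1\rangle\ge\rho^2M\Bigl\langle\sum_QP(t_Q)\Bigr\rangle-C\eta\rho^2N,\qquad P(t)=gt^2+\tfrac16Dt^3 . \tag{24}$$

For all $t\ge0$ we have $P(t)\ge-3g^2t/(2D)$. Since $\eta$ is arbitrary, this proves (18) and the second case of (17).

If $g\ge-D/3$, then for $t\ge0$
$$P(t)-P(1)-P'(1)(t-1)=(t-1)^2\bigl(g+\tfrac16D(t+2)\bigr)\ge0.$$
In the thermodynamic limit, $(1+o(1))N/M$ cubes meet the box. Summing the tangent bound over them shows that the right side of (24) is at least $(P(1)-C\eta-o(1))\rho^2N$. This proves the first case of (17). $\square$

In terms of the scattering length, (17) is the convex envelope of $4\pi a\rho^2+D\rho^3/6$. For small $a<0$ this envelope is linear up to the density $12\pi|a|/D$, and (18) gives the energy per particle $-24\pi^2a^2/D$. These are the density and energy predicted for the dilute liquid in [4, 19].

## 6. An example

We construct a potential with two narrow wells inside a repulsive barrier. The wells are placed so that two particles attracted by the same third particle repel each other.

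Let $p$ be an integer with $h:=4p(p-1)\ge64g_0$, where $g_0=800\pi^2$. Define
$$\varphi(r)=\begin{cases}A'\,r^{-1}\sin kr,&r<1/20,\\[2pt]A\,r^{-1}(1-2r)_+^p,&r\ge1/20.\end{cases}$$
Choose $A$ so that $\varphi(7/20)=1$. Choose $k\in(10\pi,20\pi)$ and $A'>0$ so that $\varphi$ is $C^1$; the condition on $k$ is $k\cot(k/20)=-20p/9$. The function $\varphi$ is non-increasing. Fix a vector $e$ of length $1/4$ and set
$$\omega(x)=\varphi(|x-e|)+\varphi(|x+e|),\qquad f=1+\omega,\qquad v=2\Delta f/f. \tag{25}$$

**Theorem 6.1.** *The potential (25) is bounded, even, supported in the unit ball, and satisfies (1) and (2).*

**Proof.** Only (2) needs an argument. Call the balls $B(\pm e,1/20)$ the *wells*, and let $\mu=\varphi(1/20)\ge1$. Direct computation gives:

- in the wells, $\omega\ge\mu$ and $v\ge-g_0$;
- outside the wells, $f\le3\mu$ and $v\ge2h\omega/f$;
- points within $1/10$ of $0$ or $\pm2e$ lie outside the wells and have $\omega\ge1$ and $v\ge h$.

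Write $v_{ij}=v(x_i-x_j)$, and similarly $\omega_{ij}$ and $f_{ij}$. Put $G_i=1+\sum_{j\ne i}\omega_{ij}$ and $\tilde Y_i=\nabla_i\log G_i$. Integration by parts gives
$$H[\Psi]=\sum_i\int|\nabla_i\Psi-\tilde Y_i\Psi|^2+\tfrac12\langle\mathcal W\rangle,$$
where
$$\mathcal W=\sum_{i\ne j}v_{ij}\Bigl(1-\frac{f_{ij}}{G_i}\Bigr)=\sum_{i,j,k\text{ distinct}}\frac{v_{ij}\omega_{ik}}{G_i}.$$
Say that $i$ and $j$ are *bonded* if $x_i-x_j$ lies in a well. Let $S$ be the sum of the terms in which $i$ and $j$ are not bonded. All these terms are non-negative.

If $j$ is bonded to $i$ and $k$ is not, then
$$v_{ij}\omega_{ik}\ge-g_0\omega_{ik}\ge-\tfrac12v_{ik}\omega_{ij}.$$
Such terms add up to at least $-S/2$.

The terms with both $j$ and $k$ bonded to $i$ add up to at least $-g_0\sum_im_i\mathbf 1\{m_i\ge2\}$, where $m_i$ is the number of bonds at $i$. Let $s_j$ count the $k\ne j$ that share a bonded neighbour with $j$. For such a pair, $v_{jk}\ge h$ and $1-f_{jk}/G_j\ge1/4$. Hence $S\ge\frac h4\sum_js_j$. Since $s_j\ge m_i-1$ for every $i$ bonded to $j$,
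$$\sum_js_j\ge\sum_{\text{bonds }\{i,j\}}\Bigl(\frac{m_i-1}{m_j}+\frac{m_j-1}{m_i}\Bigr)\ge\frac14\sum_im_i\mathbf 1\{m_i\ge2\}.$$
The last step holds because each bond with $\max(m_i,m_j)\ge2$ contributes at least $1/2$. The terms in question therefore add up to at least $-S/4$, and $\mathcal W\ge S/4$.

Let $\nu_i'=d_i(1/10)\mathbf 1\{d_i(1/10)\ge2\}$. The third property in the list gives $S\ge h(3\mu+1)^{-1}\sum_i\nu_i'$. Thus
$$H[\Psi]\ge c\sum_i\int\tilde p_i,\qquad\tilde p_i=|\nabla_i\Psi-\tilde Y_i\Psi|^2+\nu_i'\Psi^2 . \tag{26}$$

It remains to pass from radius $1/10$ to radius $4$. Let $n_y$ and $n_y'$ be the numbers of particles in $B(y,5)$ and $B(y,6)$. Since $\sum_i\nu_i\le C\int n_y^2\mathbf 1\{n_y\ge3\}\,dy$, it is enough to prove
$$\bigl\langle n_y^2\mathbf 1\{n_y\ge3\}\bigr\rangle\le C\sum_i\int_{\{x_i\in B(y,6)\}}\tilde p_i . \tag{27}$$
Partition $B(y,6)$ into $k_0$ sets of diameter at most $1/10$. On configurations with $n_y'\ge3k_0$, the pigeonhole principle gives $n_y^2\le C\sum_{x_i\in B(y,6)}\nu_i'$.

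On the remaining configurations, fix the $n\ge3$ labels in $B(y,5)$ and freeze the other particles. Then $n<3k_0$, and the fields $\tilde Y_i$ of the moving particles are uniformly bounded on $\Omega=B(y,5)^n$. On $\Omega_0=B(y,1/20)^n$ these particles have $\nu_i'\ge2$. Moreover,
$$\int_\Omega\Psi^2\le C\int_\Omega|\nabla\Psi-\tilde Y\Psi|^2+C\int_{\Omega_0}\Psi^2,$$
uniformly over fields $\tilde Y$ with a given bound. Otherwise Rellich's theorem and weak-$*$ compactness would produce a bounded field $Y$ and a non-zero $\psi\in H^1(\Omega)$ with $\nabla\psi=Y\psi$ and $\psi=0$ on $\Omega_0$. This is impossible by Gronwall's inequality along almost every ray from the centre of $\Omega_0$.

This proves (27). Integration over $y$ and (26) give (2). $\square$

Theorem 5.1 therefore holds unconditionally for the pair potential (25).

## References

[1] Basti G, Brooks M, Cenatiempo S, Olgiati A and Schlein B 2026 arXiv:2609.25314

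[2] Baumgartner B 1997 *J. Phys. A: Math. Gen.* **30** L741

[3] Brooks M, Oldenburg J and Saint Aubin D 2026 arXiv:2605.06844

[4] Bulgac A 2002 *Phys. Rev. Lett.* **89** 050402

[5] Dyson F J 1957 *Phys. Rev.* **106** 20

[6] Fournais S and Solovej J P 2020 *Ann. Math.* **192** 893; 2023 *Invent. Math.* **232** 863

[7] Golovaty Yu D and Hryniv R O 2010 *J. Phys. A: Math. Theor.* **43** 155204 (arXiv:0911.1046)

[8] Hoffmann-Ostenhof M and Hoffmann-Ostenhof T 1977 *Phys. Rev. A* **16** 1782

[9] Lee J O 2009 *J. Stat. Phys.* **134** 1 (arXiv:0803.0533)

[10] Lewin M 2011 *J. Funct. Anal.* **260** 3535

[11] Lieb E H and Yngvason J 1998 *Phys. Rev. Lett.* **80** 2504

[12] Mestrom P M A, Colussi V E, Secker T, Groeneveld G P and Kokkelmans S J J M F 2020 *Phys. Rev. Lett.* **124** 143401

[13] Nam P T, Ricaud J and Triay A 2022 *J. Math. Phys.* **63** 071903

[14] Tan S 2008 *Phys. Rev. A* **78** 013636

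[15] Šeba P 1985 *Lett. Math. Phys.* **10** 21

[16] Visconti F L A 2024 Ground state energy of the low density Bose gas with two-body and three-body interactions, arXiv preprint

[17] Yau H-T and Yin J 2009 *J. Stat. Phys.* **136** 453

[18] Yin J 2010 *Commun. Math. Phys.* **295** 1 (arXiv:0808.4066)

[19] Zwerger W 2019 *J. Stat. Mech.* 103104
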